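\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem~A}
\newtheorem*{corB}{Corollary~B}
\newtheorem*{thmC}{Theorem~C}
\newtheorem*{thmD}{Theorem~D}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\A{{\mathbb A}}
\def\P{{\mathbb P}}
\def\cO{\mathcal{O}}
\def\cJ{\mathcal{J}}
\def\cS{\mathcal{S}}
\def\cW{\mathcal{W}}
\def\l{\lambda}
\def\d{\delta}
\def\s{\sigma}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Jac}{Jac}

\title[Degree growth of polynomial maps]{Degree growth of polynomial maps \\ and linear recurrences}
\author{Claude}
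\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the degrees of the iterates of a polynomial self-map of affine space satisfy a linear recurrence when its dynamical degrees satisfy $\l_3<\l_1$ and $\l_2<\l_1^2$. This covers all non-resonant polynomial automorphisms of three-dimensional space. When $\l_3<\l_1$ and $\l_2=\l_1^2$, we show that the degrees grow like $\l_1^n$ or like $n\l_1^n$. We also find the optimal error term in the degree growth of any non-resonant polynomial map.
\end{abstract}

\maketitle

\section{Introduction}

A dominant rational map $f:\P^d\dashrightarrow\P^d$ has one degree $\deg_k(f)$ in each codimension $k$, namely the degree of the preimage of a general linear space of that codimension. We write $\deg(f)=\deg_1(f)$. The sequences $\deg_k(f^n)$ are submultiplicative~\cite{RS}, and their exponential growth rates $\l_k=\l_k(f)\ge1$ are the \emph{dynamical degrees} of $f$. The function $k\mapsto\log\l_k$ is concave, so $\l_2\le\l_1^2$. We call $f$ \emph{resonant} when equality holds.

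We say that a sequence is \emph{linear recurrent} if it satisfies a linear recurrence with constant coefficients from some index on, that is, if its generating series is rational. Bellon and Viallet~\cite{BV} conjectured that $\deg(f^n)$ has this property. This holds for birational maps of the plane~\cite{DiF}. It fails for some monomial maps~\cite{HP}, whose degree growth was determined by Favre--Wulcan~\cite{FW} and Lin~\cite{Li}, and $\l_1$ can even be transcendental~\cite{BDJ}.

This paper deals with dominant \emph{polynomial} maps $f:\A^d\to\A^d$, $d\ge2$, over a field of characteristic zero. For $d=2$, Favre and Jonsson~\cite{FJ1,FJ2} proved that $\deg(f^n)$ is always linear recurrent. For $d\ge3$, exact results concern special families, see e.g.~\cite{BvS}, while the general results are asymptotic. Dang and Favre~\cite{DaF} showed that any non-resonant rational map satisfies
\begin{equation}\label{eq:DF}
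\deg(f^n)=C\l_1^n+O(\mu^n)\quad\text{for all }\mu>\sqrt{\l_2},
\end{equation}
and that the dynamical degrees of automorphisms of $\A^3$ are algebraic. Hu~\cite{Hu} extended such asymptotics to all codimensions, and proved that $\deg_k(f^n)/\l_k^n$ is always polynomially bounded. Our main result gives linear recurrences in any dimension.

\begin{thmA}
Let $f:\A^d\to\A^d$, $d\ge3$, be a dominant polynomial map with $\l_3<\l_1$.
\begin{enumerate}
\item If $\l_2<\l_1^2$, then $\deg(f^n)$ is linear recurrent.
\item If $\l_2=\l_1^2$, then either $\deg(f^n)\asymp\l_1^n$, or $\deg(f^n)$ is linear recurrent and $\deg(f^n)\asymp n\l_1^n$.
\end{enumerate}
\end{thmA}

Here $\asymp$ means that the ratio is bounded away from $0$ and $\infty$. The recurrence has characteristic polynomial $\chi(X)(X^p-q)$, where $\chi$ is the minimal polynomial of $\l_1$ and $p,q$ are positive integers. In case (1) the same holds for $\deg(P\circ f^n)$, for any polynomial $P\neq0$. When $d=3$, the number $\l_3$ is the topological degree, and we obtain:

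\begin{corB}
Let $f$ be a polynomial automorphism of $\A^3$ with $\l_1(f)>1$. Then $\deg(f^n)\asymp\l_1^n$ or $\deg(f^n)\asymp n\l_1^n$. If $\l_1(f^{-1})\ne\l_1(f)^2$, then $\deg(f^n)$ is linear recurrent. At least one of $f$ and $f^{-1}$ satisfies this condition.
\end{corB}

The assumption $\l_3<\l_1$ cannot be dropped, even in dimension three; see Section~\ref{sec:ex}. Without it, we can still improve~\eqref{eq:DF}.

\begin{thmC}
Let $f:\A^d\to\A^d$ be a dominant polynomial map with $\l_2<\l_1^2$. Then there is $C>0$ such that
\[
\deg(f^n)=C\l_1^n+O\left(\deg_2(f^n)\,\l_1^{-n}\right).
\]
If $\l_2<\l_1$, then $\l_1$ is a Pisot number (possibly a rational integer).
\end{thmC}

By Hu's bound, the error is $O(n^r(\l_2/\l_1)^n)$ for some $r$. Thus the estimate found for monomial maps in~\cite[Theorem~D]{FW} holds, for $k=1$, for all polynomial maps. The rate $\l_2/\l_1$ is smaller than $\sqrt{\l_2}$, and it is optimal by Section~\ref{sec:ex}. The theorem is false for rational maps, since Salem numbers occur as dynamical degrees of birational maps of the plane~\cite{Mc}.

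Our last result concerns the case $\l_1=1$. Among the open questions in the introduction of~\cite{Ca} is whether a polynomial map of $\C^3$ can have degree growth $n^a$ with $a\ge3$. It cannot, although the growth $n^4$ occurs on abelian threefolds.

\begin{thmD}
Let $f:\A^3\to\A^3$ be a dominant polynomial map with $\l_1=1$. Then $\deg(f^n)=O(n^{8/3})$. If $f$ is an automorphism, then $\deg(f^n)=O(n^2)$.
\end{thmD}

Two cases of the recurrence problem for automorphisms of $\A^3$ are left open here: the first alternative in Theorem~A\,(2), and the case $\l_1=1$. We also do not claim that the exponents in Theorem~D are optimal.

\smallskip

The proofs have three steps. First, we join the degree functions $P\mapsto\deg(P)$ and $P\mapsto\deg(P\circ f)$ by an arc of weighted degrees on a surface. The variation of degrees along this arc is measured by determinants of vertices of Newton polygons, and these are bounded by $\deg_2(f^n)$. This gives
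\[
\left|\deg(f^n)\deg(f^{n+2})-\deg(f^{n+1})^2\right|\le C\deg_2(f^n).
\]
Second differences of degree sequences are also the main tool in~\cite{HJ,Hu}, where they are estimated by the Hodge index theorem. The bound above is special to polynomial maps.

In the non-resonant case it follows that $\deg(P\circ f^n)/\deg(f^n)$ converges to an \emph{eigenvaluation} $v$. This notion is due to Favre and Jonsson~\cite{FJ1}, and for proper non-resonant maps an eigenvaluation was constructed in~\cite{DaF}. The difficulty is that $v$ need not be an Abhyankar valuation, so its residue field need not be finitely generated. The second step, which is the main one, is to replace $v$ for $n$ iterations by an Abhyankar valuation whose complexity is subexponential in $n$. For this we use multiplier ideals, in the spirit of~\cite{DEL,ELS}. When $\l_3<\l_1$, we deduce that the dynamics on the residue field of $v$ comes from self-maps of curves.

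Finally, the failure of $\deg(f^n)$ to satisfy the recurrence given by $\chi$ records the visits of one orbit on such a curve to a finite set. These visits are eventually periodic.

\smallskip

Section~\ref{sec:basics} fixes the notation. The first step and Theorem~C are in Section~\ref{sec:newton}, and the second step is in Section~\ref{sec:eigen}. We prove Theorem~A and Corollary~B in Section~\ref{sec:pfA}, and Theorem~D in Section~\ref{sec:pfD}. Section~\ref{sec:ex} contains an example.

%%%%%%%%%%

\section{Degrees and degree functions}\label{sec:basics}

\subsection{Conventions}
Degrees do not change under field extensions. We may therefore work over a countable algebraically closed field $K$ of characteristic zero, which contains the coefficients of $f$ together with $d$ elements algebraically independent over the field they generate. The linear form $\ell$ having these $d$ elements as coefficients satisfies
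\[
\deg(\ell\circ f^n)=\deg(f^n)=:d_n\quad\text{for all }n\ge0 .
\]
Set $R=K[x_1,\dots,x_d]$, $K(x)=\operatorname{Frac}R$, $D=d_1$ and $\l=\l_1$. By submultiplicativity, $d_n\ge\l^n$. The letter $C$ denotes positive constants independent of $n$.

\begin{lem}\label{lem:const}
There are $S,c>0$ such that, for all $P\in R\setminus\{0\}$ and all $i$,
\[
\deg((\partial_iP)\circ f)\le\deg(P\circ f)+S\quad\text{and}\quad\deg(P\circ f)\ge c\deg(P).
\]
In particular, $c\,d_n\le d_{n+1}\le D\,d_n$.
\end{lem}

\begin{proof}
By the chain rule and Cramer's rule, $\Jac(f)\cdot(\partial_iP)\circ f$ is a combination of the $\partial_j(P\circ f)$ whose coefficients are minors of the Jacobian matrix. Since $\Jac(f)\ne0$, we can take $S=dD$.

Let $p=\deg(P)\ge1$, $q=\deg(P\circ f)\ge1$ and $m=\lfloor p/q\rfloor$. The polynomials $P^jQ$, where $0\le j\le m$ and $Q$ is a monomial of degree less than $p$, are linearly independent. There are at least $(m+1)p^d/d!$ of them. After composition with $f$ they remain independent, and have degree at most $(D+1)p$. Hence $p/q<m+1\le(D+1+d)^d$.
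\end{proof}

For $h\in K(x)$, let $\hgt(h)$ be the maximum of the degrees of its numerator and denominator.

\begin{lem}\label{lem:bezout}
Let $h_1,\dots,h_d\in K(x)$, and assume that $h_1\circ f^n,\dots,h_k\circ f^n,h_{k+1},\dots,h_d$ are algebraically independent. Then the degree of $K(x)$ over the field they generate is at most $\deg_k(f^n)\prod_i\hgt(h_i)$.
\end{lem}

\begin{proof}
Take a smooth model of $\P^d$ on which $f^n$ and these $d$ maps to $\P^1$ are regular. The degree in question is the intersection number $F_1\cdots F_d$ of their fibers. Let $H_0$ and $H_n$ be the pullbacks of the hyperplane class by the identity and by $f^n$. The class $\hgt(h_i)H_n-F_i$ is effective for $i\le k$, and $\hgt(h_i)H_0-F_i$ is effective for $i>k$. As $F_i$, $H_0$ and $H_n$ are nef and $H_n^k\cdot H_0^{d-k}=\deg_k(f^n)$, the bound follows.
\end{proof}

\subsection{Degree functions}\label{sec:val}
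A \emph{degree function} is a map $w:K(x)\to\R\cup\{-\infty\}$ such that $-w$ is a valuation that is trivial on $K$. A \emph{unit} of $w$ is an element $h$ with $w(h)=0$. It has a non-zero residue $\bar h$ in the residue field $K_w=\{w\le0\}/\{w<0\}$. We set $f_*w(h)=w(h\circ f)$. Composition with $f$ embeds $K_{f_*w}$ into $K_w$. We use two standard facts, valid for valuations of any rank~\cite[Ch.~VI, \S8.1 and \S10.3]{Bou}.
\begin{itemize}
\item[(V1)] Suppose that $a_1,\dots,a_r$ have $\Q$-linearly independent values, and that $\varphi_1,\dots,\varphi_s$ are units with algebraically independent residues. Then $a,\varphi$ are algebraically independent. The value group of $K(a,\varphi)$ is generated by the values of the $a_i$, and its residue field is $K(\bar\varphi)$.
\item[(V2)] In a finite extension of valued fields, the index of the value groups and the degree of the residue fields are at most the degree of the extension.
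\end{itemize}

Define
\[
\d_n=f^n_*\deg,\qquad v_n=\d_n/d_n ,
\]
so that $\d_n(P)=\deg(P\circ f^n)$. Let $\cW$ be the closure of $\{v_n\}$ for pointwise convergence on $K(x)^*$. Its elements are degree functions $v$ with $v(\ell)=1$ and $0\le v(P)\le\deg(P)$ for $P\in R\setminus\{0\}$. Since $K$ is countable, $\cW$ is compact and metrizable.

%%%%%%%%%%

\section{Newton polygons -- Proof of Theorem C}\label{sec:newton}

Theorem~C is a consequence of the following estimate, which holds for every dominant polynomial map.

\begin{thm}\label{thm:key}
There is $C>0$ such that, for all $n\ge0$ and $P\in R\setminus\{0\}$,
\begin{equation}\label{eq:key}
|v_{n+1}(P)-v_n(P)|\le C\deg(P)\,\frac{\deg_2(f^n)}{d_n^2}.
\end{equation}
In particular, taking $P=\ell\circ f$,
\begin{equation}\label{eq:ratio}
\left|\frac{d_{n+2}}{d_{n+1}}-\frac{d_{n+1}}{d_n}\right|\le CD\,\frac{\deg_2(f^n)}{d_n^2}.
\end{equation}
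\end{thm}

\subsection{Proof of Theorem~C}
Put $\varepsilon_n=\deg_2(f^n)\l^{-2n}$. Then $\varepsilon_{n+j}\le\varepsilon_n\varepsilon_j$ and $\sum\varepsilon_j<\infty$, so $\sum_{m\ge n}\varepsilon_m=O(\varepsilon_n)$. By~\eqref{eq:ratio}, the ratios $d_{n+1}/d_n$ converge, necessarily to $\l$, and $d_{n+1}/d_n=\l+O(\varepsilon_n)$. Multiplying these estimates, we get $d_n/\l^n=C+O(\varepsilon_n)$ with $C\ge1$.

If $\l_2<\l_1$, the distance from $C\l^n$ to $\Z$ decays exponentially. By Pisot's theorem~\cite[Ch.~I]{Sa}, square summability of these distances implies that $\l$ is a Pisot number.\qed

\subsection{Proof of Theorem~\ref{thm:key}}
For $F\in R\setminus\{0\}$ and $s\in\R$, set
\[
\gamma_s(F)=\max_{a}\left\{\deg((\partial^aF)\circ f)+s|a|\right\},
\]
where $a$ runs over all multi-indices. This is a continuous, piecewise linear and non-decreasing function of $s$. Lemma~\ref{lem:const} gives $\gamma_{-S}(F)=\deg(F\circ f)$. Moreover $\gamma_D(F)=D\deg(F)$, because $\deg((\partial^aF)\circ f)\le D(\deg F-|a|)$, with equality for some $a$ with $|a|=\deg F$.

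Fix $n$ and a non-constant $P$. Let $F=P\circ f^n$, $G=\ell\circ f^n$, $p(s)=\gamma_s(F)$ and $q(s)=\gamma_s(G)$. Then
\[
\frac{p(-S)}{q(-S)}=v_{n+1}(P),\qquad\frac{p(D)}{q(D)}=v_n(P),\qquad q\ge d_{n+1}\ge c\,d_n\ \text{ on }[-S,D].
\]
By integrating $(p/q)'$ over $[-S,D]$, we see that it suffices to prove
\begin{equation}\label{eq:wronski}
|p'(s)q(s)-p(s)q'(s)|\le D^d\deg(P)\deg_2(f^n)\quad\text{for }s\notin\Q .
\end{equation}

Pick $\alpha,\beta\in K^d$ and define $\Phi:\A^2\to\A^d$ by $\Phi(u,y)=f(u\alpha)+y\beta$. By Taylor's formula,
\[
F\circ\Phi=\sum_a\frac{\beta^a}{a!}\,(\partial^aF)(f(u\alpha))\,y^{|a|}.
\]
So for general $(\alpha,\beta)$, the number $p(s)$ is the degree of $F\circ\Phi$ for the weights $(1,s)$ on $(u,y)$, and similarly for $q(s)$ and $G\circ\Phi$. Let $s$ be irrational. The two polynomials then have unique leading monomials $u^iy^j$ and $u^{i'}y^{j'}$, and the left hand side of~\eqref{eq:wronski} equals $W=|ij'-i'j|$.

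Assume $W\ne0$. By (V1), the polynomials $F\circ\Phi$ and $G\circ\Phi$ are algebraically independent, and the value group of the field they generate has index $W$ in $\Z+s\Z$. By (V2), $W$ is at most the degree of the dominant map $(F,G)\circ\Phi:\A^2\to\A^2$. This degree is the number of points in $\Phi^{-1}(Z)$, where $Z\subset\A^d$ is a general fiber of $(F,G)$.

Lemma~\ref{lem:bezout}, applied to $P$, $\ell$ and $d-2$ general linear forms, shows that $\deg Z\le\deg(P)\deg_2(f^n)$. The set $\Phi^{-1}(Z)$ is cut out in $Z\times\A^2$ by the $d$ equations $x=\Phi(u,y)$, which have degree at most $D$. B\'ezout's inequality~\cite[Example~12.3.1]{Fu} now gives~\eqref{eq:wronski}.\qed

%%%%%%%%%%

\section{Eigenvaluations}\label{sec:eigen}

We call $v\in\cW$ an \emph{eigenvaluation} if $f_*v=\l v$. Fix such a $v$. Let $\Gamma\subset\R$ be the $\Q$-vector space spanned by its values, let $\rho=\dim_\Q\Gamma\ge1$, and let $e$ be the transcendence degree of $K_v$ over $K$. By (V1), $\rho+e\le d$.

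Multiplication by $\l$ defines an endomorphism $B$ of $\Gamma$. Hence $\l$ is algebraic, as observed in~\cite{DaF}, and the characteristic polynomial of $B$ is a power of the minimal polynomial of $\l$. Composition with $f$ induces a $K$-embedding $\s:K_v\to K_v$.

\begin{thm}\label{thm:structure}
Let $v$ be an eigenvaluation.
\begin{enumerate}
\item For $0\le i\le e$ and $1\le j\le\rho$, the spectral radius of $\wedge^jB$ is at most $\l_{i+j}$.
\item Every finite subset of $K_v$ is contained in a finitely generated extension $E\subset K_v$ of $K$ such that $\s(E)\subset E$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:structure}
Let $v$ be an eigenvaluation. Then all conjugates of $\l$ have modulus at most $\l$. If $\l_3<\l_1$, then $e\le1$; if moreover $v$ takes a transcendental value, then $e=0$.
\end{cor}

\begin{proof}
The first two claims are the cases $(i,j)=(0,1)$ and $(2,1)$. If $\Gamma$ contains a transcendental number, then it has dimension at least two over $\Q(\l)$, since it also contains $v(\ell)=1$. So $\l$ is a multiple eigenvalue of $B$. If $e\ge1$, the case $(i,j)=(1,2)$ would give $\l^2\le\l_3$.
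\end{proof}

To prove the theorem, we construct degree functions of controlled complexity that behave like $v$ for a long time.

\subsection{Approximation by polynomials of low degree}

\begin{lem}\label{lem:approx}
Let $M\ge1$ be an integer, and let $w$ be a degree function such that $w(Q)\le v(Q)+1$ for all $Q\in R$ of degree at most $M$. Then
\[
w(P)\le v(P)+\frac{d+2}{M}\deg(P)\quad\text{for all }P\in R\setminus\{0\}.
\]
\end{lem}

\begin{proof}
Let $p=\deg(P)\ge1$, let $\Delta\subset\P^d$ be the divisor of degree $p$ defined by $P$, and let $\cJ$ be the multiplier ideal of the $\Q$-divisor $\frac Mp\Delta$, which has degree $M$. By Nadel vanishing and Castelnuovo--Mumford regularity~\cite[Prop.~9.4.26]{La}, the sheaf $\cJ\otimes\cO(M)$ is generated by global sections $Q_1,\dots,Q_r$. We view them as polynomials of degree at most $M$. By subadditivity (\cite{DEL}, \cite[Thm.~9.5.20]{La}),
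\[
\cO(-M\Delta)=\cJ(M\Delta)\subset\cJ^p .
\]
So $P^M$ is a combination of products of $p$ of the $Q_i$, with coefficients regular at the center of $w$ on $\P^d$. Therefore
\begin{equation}\label{eq:sub}
M\,w(P)\le p\max_iw(Q_i)\le p\,(\max_iv(Q_i)+1).
\end{equation}

Next we bound $v(Q_i)$. For each $n$, we have $-\d_n=m\ord_Y$ for a prime divisor $Y$ over $\P^d$ and an integer $m\ge1$. The map $f^n$ sends the hyperplane at infinity $H$ onto $Y$ with ramification index $m$, and $m\ord_Y(H)=d_n$. Let $A$ be the log discrepancy of $Y$ over $\P^d$. The form $\omega=dx_1\wedge\dots\wedge dx_d$ has divisor $-(d+1)H$ on $\P^d$, so
\[
mA-(d+1)d_n=m(1+\ord_Y\omega)=1+\ord_H(f^{n*}\omega)=-d-\deg\Jac(f^n)<0 .
\]
By the definition of $\cJ$, the section $Q_i$ vanishes along $Y$ to order greater than $\frac Mp\ord_Y(\Delta)-A$. Multiplying by $m$, we get
\[
Md_n-\d_n(Q_i)\ge\tfrac Mp\left(p\,d_n-\d_n(P)\right)-(d+1)d_n .
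\]
Thus $v_n(Q_i)\le\frac Mpv_n(P)+d+1$ for all $n$, and the same holds for $v\in\cW$. Together with~\eqref{eq:sub}, this proves the lemma.
\end{proof}

\subsection{Adapted degree functions}
Choose $a_1=\ell,a_2,\dots,a_\rho\in R$ whose values under $v$ form a basis of $\Gamma$, and let $R'=R[(a_1\cdots a_\rho)^{-1}]$. For each $P\in R\setminus\{0\}$ there are $N\ge1$ and $b\in\Z^\rho$ such that $P^Na^{-b}\in R'$ is a unit of $v$. It follows that every unit of $v$ has a power that is a quotient of two units of $v$ lying in $R'$. So we can choose units $\varphi_1,\dots,\varphi_e\in R'$ of $v$ whose residues form a transcendence basis of $K_v$.

We say that a degree function $w$ is \emph{adapted} if $w(a_i)=v(a_i)$ for all $i$, and the $\varphi_i$ are units of $w$ with algebraically independent residues. For adapted degree functions, upper bounds imply equalities.

\begin{lem}\label{lem:rigid}
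For each finite set $\cS\subset K(x)$ there is $\eta>0$ with the following property. If $w$ is adapted and $w\le v+\eta\deg$ on $R$, then $w=v$ on $\cS$, and $\l^{-1}f_*w$ is adapted.
\end{lem}

\begin{proof}
For the first claim it suffices to treat one polynomial $P\ne0$. Let $\xi=P^Na^{-b}$ be a unit of $v$. Since $\bar\xi\neq0$ is algebraic over $K(\bar\varphi)$, there are polynomials $c_0,\dots,c_r$ with $r\ge1$ and $c_0c_r\ne0$ such that $T=\sum c_j(\varphi)\xi^j$ satisfies $v(T)<0$. As $T\in R'$ and $w(a_i)=v(a_i)$, we have $w(T)<0$ if $\eta$ is small. Each non-zero $c_j(\varphi)$ is a unit of $w$. If $w(\xi)\ne0$, we would get $w(T)=\max\{0,rw(\xi)\}\ge0$. Hence $w(\xi)=0$, that is, $w(P)=v(P)$.

For the second claim, note that $\s(\bar\varphi)$ is also a transcendence basis of $K_v$. So for each $i$ there is a non-zero polynomial $G_i(Y,X_1,\dots,X_e)$ with $v(G_i(\varphi_i,\varphi\circ f))<0$. If $g_i(X)$ is its leading coefficient in $Y$, then $g_i(\varphi\circ f)$ is a unit of $v$. Add to $\cS$ the elements
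\[
a_i\circ f,\qquad\varphi_i\circ f,\qquad G_i(\varphi_i,\varphi\circ f),\qquad g_i(\varphi\circ f).
\]
By the first claim, $\l^{-1}f_*w$ takes the required values on the $a_i$ and the $\varphi_i$. Moreover, in $K_w$ the residues of the $\varphi_i$ are algebraic over those of the $\varphi_i\circ f$. Since the former are algebraically independent, so are the latter.
\end{proof}

\begin{prop}\label{prop:shadow}
Fix a finite set $\cS\subset K(x)$. There are integers $M_n\ge1$ with $M_n^{1/n}\to1$ such that, for each $n$, some degree function $w$ has the following properties.
\begin{enumerate}
\item[(a)] For $0\le j\le n$, the function $w_j=\l^{-j}f^j_*w$ is adapted and equals $v$ on $\cS$.
\item[(b)] There are units $z_1,\dots,z_{d-\rho-e}$ of $w$ with $\hgt(z_i)\le M_n$, such that the residues of $\varphi,z$ in $K_w$ are algebraically independent.
\end{enumerate}
\end{prop}

\begin{proof}
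Take $\eta$ as in Lemma~\ref{lem:rigid}, and set
\[
M=M_n=\Big\lceil(d+2)\,\eta^{-1}\max_{j\le n}d_j\l^{-j}\Big\rceil .
\]
Then $M_n^{1/n}\to1$. Choose a basis $(Q_i)$ of the space of polynomials of degree at most $M$ that is compatible with the filtration by $v$, so that $v(\sum c_iQ_i)=\max\{v(Q_i):c_i\ne0\}$. Put $z_i=Q_i/\ell^{\lceil v(Q_i)\rceil}$. Then $v(z_i)\le0$, and $\hgt(z_i)\le M$ because $0\le v(Q_i)\le M$.

Let $L=K(a,\varphi)$, and let $(O,\mathfrak m)$ be the valuation ring of $v$ on $L$. By (V1), its residue field is $K(\bar\varphi)$. The $O$-algebra $O[z]$ generated by all the $z_i$ has fraction field $K(x)$. It is contained in the valuation ring of $v$, so $O[z]/\mathfrak mO[z]\neq0$. For a domain of finite type over a valuation ring contained in it, a non-empty special fiber has the same dimension as the generic fiber~\cite[Tag~00QK]{St}. So there is a prime ideal $\mathfrak p\supset\mathfrak mO[z]$ with $\dim O[z]/\mathfrak p=d-\rho-e$. After renumbering, the classes of $z_1,\dots,z_{d-\rho-e}$ modulo $\mathfrak p$ are algebraically independent over $K(\bar\varphi)$.

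Take a valuation ring of $K(x)$ dominating $O[z]_{\mathfrak p}$. It meets $L$ in $O$. By (V1) and (V2), its value group contains that of $O$ with finite index. It is therefore given by a real-valued degree function $w$ that equals $v$ on $L$. This $w$ is adapted and satisfies (b).

As $w(z_i)\le0$ for all $i$ and $w(\ell)=1$, we have $w(Q_i)\le v(Q_i)+1$. By the choice of basis, Lemma~\ref{lem:approx} applies to $w$. For $j\le n$ and $P\in R\setminus\{0\}$, it gives
\[
w_j(P)\le\l^{-j}\Big(v(P\circ f^j)+\frac{d+2}M\,d_j\deg(P)\Big)\le v(P)+\eta\deg(P).
\]
Now (a) follows from Lemma~\ref{lem:rigid} by induction on $j$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:structure}}
(1) Take $w$ as in Proposition~\ref{prop:shadow}, with $\cS=\emptyset$. Write $\l^nv(a_r)=\sum_s(B^n)_{rs}\,v(a_s)$. Choose a $j\times j$ minor $\mu_n$ of this matrix of maximal modulus, with rows $I$ and columns $J$. Since $w_0$ and $w_n$ are adapted, the values under $w$ of the $\rho$ functions
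\[
a_r\circ f^n\ \ (r\in I),\qquad a_s\ \ (s\notin J)
\]
have determinant $\pm\mu_n\neq0$ in the basis $(v(a_s))$. The residues of $\varphi_1\circ f^n,\dots,\varphi_i\circ f^n$ in $K_w$ are algebraically independent. We complete these $i$ units by $d-\rho-i$ of the units $\varphi,z$ so that the residues remain independent.

Let $L'$ be the field generated by these $d$ functions. By (V1), its value group is generated by the $\rho$ values above. Since the value group of $w$ contains all the $v(a_s)$, that of $L'$ has index at least $|\mu_n|$ in it. By (V2) and Lemma~\ref{lem:bezout},
\[
|\mu_n|\le[K(x):L']\le CM_n^d\deg_{i+j}(f^n).
\]
We conclude by taking $n$-th roots.

\smallskip

(2) Let $\psi$ be a finite tuple of units of $v$ containing $\varphi$, and set $E_j=K(\bar\psi,\s\bar\psi,\dots,\s^j\bar\psi)$. These fields are finite over $K(\bar\varphi)$, and we must show that they stabilize. We have
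\[
[E_{j+2}:E_{j+1}]\le[\s E_{j+1}:\s E_j]=[E_{j+1}:E_j].
\]
After replacing $\psi$ by $(\psi,\psi\circ f,\dots,\psi\circ f^{j_0})$ for $j_0$ large, we may assume that $[E_{j+1}:E_j]=q$ for all $j$. Comparing degrees then gives
\begin{equation}\label{eq:tensor}
E_{j+1}=E_j\otimes_{\s^jE_0}\s^jE_1 .
\end{equation}

Let $G_1,\dots,G_r$ generate the prime ideal of polynomial relations over $K$ between $(\bar\psi,\s\bar\psi)$. Let $\cS$ consist of the entries of $\psi$ and $\psi\circ f$ and of the $G_k(\psi,\psi\circ f)$, and take $w$ as in Proposition~\ref{prop:shadow}. For $j\le n$, the residues of $(\psi\circ f^j,\psi\circ f^{j+1})$ in $K_w$ satisfy the relations $G_k$. They generate a field of transcendence degree at least $e$, because $w_j$ is adapted. So they satisfy no other relations, and they define an embedding $\s^jE_1\to K_w$.

By~\eqref{eq:tensor} and induction, these embeddings glue to an embedding $E_n\to K_w$. The residues of the $z_i$ are algebraically independent over its image. Hence, by (V1), (V2) and Lemma~\ref{lem:bezout},
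\[
q^n\le[E_n:K(\bar\varphi)]\le[K_w:K(\bar\varphi,\bar z)]\le[K(x):K(a,\varphi,z)]\le CM_n^d .
\]
Letting $n\to\infty$, we get $q=1$.\qed

%%%%%%%%%%

\section{Linear recurrences -- Proof of Theorem A}\label{sec:pfA}

As soon as an eigenvaluation exists, $\l$ is algebraic. Let $\chi(X)=\sum_{j=0}^{m}\chi_jX^j\in\Z[X]$ be its minimal polynomial. For $P\in R\setminus\{0\}$ put $\psi_P=\prod_j(P\circ f^j)^{\chi_j}$. Then
\begin{equation}\label{eq:defect}
\sum_{j=0}^m\chi_j\,\d_{n+j}(P)=\d_n(\psi_P).
\end{equation}
The function $\psi_P$ is a unit of every eigenvaluation $v$, since $v(\psi_P)=\chi(\l)v(P)=0$. So we need to understand the values of $\d_n$ on units.

\subsection{Orbits near an eigenvaluation}

\begin{prop}\label{prop:local}
Let $v$ be an eigenvaluation with $e\le1$, and let $\psi$ be a unit of $v$. There are an open neighborhood $U\subset\cW$ of $v$, an integer $N$ and a finite set $\Sigma$ of pairs of positive integers with the following property. Let $I$ be an interval of integers, finite or not, such that $v_n\in U$ for all $n\in I$. Then $I$ splits into an initial segment $I_1$ and a final segment $I_2$, possibly empty, such that:
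\begin{enumerate}
\item[(a)] $\d_n(\psi)=0$ for all $n\in I_1$, with at most $N$ exceptions;
\item[(b)] for some $(p,q)\in\Sigma$, we have $\d_{n+p}(\psi)=q\,\d_n(\psi)$ whenever $n,n+p\in I_2$.
\end{enumerate}
If $e=0$, one can choose $U$ so that $w(\psi)=0$ for all $w\in U$.
\end{prop}

\begin{proof}
If $e=0$, then $K_v=K$. So $v(\psi-t)<0$ for some $t\in K^*$, and we take $U=\{w:w(\psi-t)<0\}$.

Assume $e=1$. By Theorem~\ref{thm:structure}\,(2), $\bar\psi$ lies in a $\s$-stable subfield of $K_v$ that is the function field of a smooth projective curve $X$. On this field, $\s$ is the pullback by a non-constant morphism $g:X\to X$. Let $Z\subset X$ be the finite set of zeros and poles of $\bar\psi$, and let $Z'$ be the union of the periodic cycles of $g$ that meet $Z$. For $y\in Z'$, let $r_y$ be the ramification index of $g$ at $y$, and let $\pi_y$ be a unit of $v$ whose residue is a local parameter on $X$ at $y$. Denote by $\xi_1,\dots,\xi_s$ the units
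\begin{equation}\label{eq:list}
\psi,\qquad\psi\,\pi_y^{-\ord_y\bar\psi},\qquad(\pi_{g(y)}\circ f)\,\pi_y^{-r_y}\qquad(y\in Z').
\end{equation}
The residues of the last two have neither a zero nor a pole at $y$.

Choose units $\theta_0,\dots,\theta_k$ of $v$ whose residues define an embedding $X\subset\P^k$. Let $\widehat X$ be the image of $X$ in $\P^k\times\P^k\times(\P^1)^s$ under $(\mathrm{id},g,\bar\xi_1,\dots,\bar\xi_s)$. Consider the $K(x)$-point
\[
\Theta=\left([\theta],\,[\theta\circ f],\,[1:\xi_1],\dots,[1:\xi_s]\right)
\]
of this product. All its coordinates are units of $v$, and its reduction at $v$ lies on $\widehat X$. Fix finitely many multihomogeneous equations $G$ for $\widehat X$. For each of them, and each monomial $\mu$ of the same multidegree, we have $v(G(\Theta)/\mu(\Theta))<0$. Let $U$ be the open set defined by these finitely many strict inequalities.

Suppose $v_n\in U$. In each factor pick a coordinate of $\Theta$ on which $\d_n$ is maximal, and take for $\mu$ the monomials in these coordinates. This shows that the reduction of $\Theta$ at $\d_n$ lies on $\widehat X$. Let $y_n$ be the scheme-theoretic point of $\P^k$ underlying the reduction of $[\theta]$ at $\d_n$. We conclude that $y_n$ is a point of $X$, closed or generic, that
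\[
y_{n+1}=g(y_n),
\]
and that $\d_n(\xi_i)=0$ unless $y_n$ is a zero or a pole of $\bar\xi_i$.

Let $I_2=\{n\in I:y_n\in Z'\}$, which is a final segment of $I$. If $n\in I_1=I\setminus I_2$ and $\d_n(\psi)\ne0$, then $y_n$ is a non-periodic point of $Z$. Each such point is visited at most once, which gives (a) with $N=\#Z$. For $n\in I_2$, the last two functions in~\eqref{eq:list} give
\[
\d_n(\psi)=\ord_{y_n}(\bar\psi)\,\d_n(\pi_{y_n}),\qquad\d_{n+1}(\pi_{y_{n+1}})=r_{y_n}\,\d_n(\pi_{y_n}).
\]
So (b) holds, with $p$ the length of the cycle and $q$ the product of the $r_y$ along it.
\end{proof}

\subsection{Proof of Theorem A in the non-resonant case}\label{sec:nonres}
Assume $\l_2<\l^2$. The right hand side of~\eqref{eq:key} is summable, so $v_n$ converges to some $v\in\cW$. Since $f_*v_n=(d_{n+1}/d_n)v_{n+1}$ and $d_{n+1}/d_n\to\l$, the limit is an eigenvaluation. By Corollary~\ref{cor:structure} it has $e\le1$.

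Apply Proposition~\ref{prop:local} to $\psi_P$ and $I=[n_0,\infty)$ with $n_0$ large. Whether or not $I_2$ is empty, there are $p,q\ge1$ such that $\d_{n+p}(\psi_P)=q\,\d_n(\psi_P)$ for all large $n$. By~\eqref{eq:defect}, the sequence $\deg(P\circ f^n)$ eventually satisfies the recurrence with characteristic polynomial $\chi(X)(X^p-q)$. Taking $P=\ell$ proves (1).\qed

\begin{rmk}
The assumption $\l_3<\l_1$ was only used here to get $e\le1$. Since $[\Q(\l):\Q]\le\rho\le d-e$, the conclusion also holds for every non-resonant map with $[\Q(\l):\Q]\ge d-1$. For $d=2$ this recovers the non-resonant case of the theorem of Favre and Jonsson. For $d=3$ it applies whenever $\l_1$ is irrational, whatever the topological degree.
\end{rmk}

\subsection{Proof of Theorem A in the resonant case}
Assume $\l_2=\l^2$ and $\l_3<\l$. We use the following consequence of Hu's theorem~\cite{Hu}: if $\l_2^2>\l_1\l_3$, then $\deg_2(f^n)=O(\l_2^n)$. For an automorphism of $\A^3$, this also follows from Theorem~C applied to $f^{-1}$.

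Set $b_n=d_n/\l^n\ge1$. Then $b_0=1$, $b_{n+1}\asymp b_n$ and $b_n^{1/n}\to1$. Put $s_n=\log(b_{n+1}/b_n)$. Theorem~\ref{thm:key} gives
\begin{equation}\label{eq:slow}
|v_{n+1}(P)-v_n(P)|\le C\deg(P)\,b_n^{-2},\qquad|s_{n+1}-s_n|\le C\,b_n^{-2}.
\end{equation}
If $(b_n)$ is bounded, we are in the first alternative of (2). So we assume that it is unbounded. We do not yet know that $b_n\to\infty$ or that $v_n$ converges, and we proceed in three steps.

\smallskip
\noindent\emph{Step 1: for each $\eta>0$, we have $|s_n|<2\eta$ whenever $b_n$ is large enough.}
Suppose that $s_n\ge2\eta$ and $Cb_n^{-2}\sum_{j\ge0}e^{-2\eta j}\le\eta$. By~\eqref{eq:slow} and induction, $s_{n+j}\ge\eta$ and $b_{n+j}\ge e^{\eta j}b_n$ for all $j\ge0$. This contradicts $b_n^{1/n}\to1$. If $s_n\le-2\eta$ and $b_n$ is large, the same induction run backwards gives $b_0\ge b_n$, which is also absurd.

Let $\Omega\subset\cW$ be the set of limits of sequences $v_{n_j}$ with $b_{n_j}\to\infty$. It is compact and non-empty, and $v_n$ is close to $\Omega$ when $b_n$ is large. Since $f_*v_n=\l e^{s_n}v_{n+1}$, Step~1 and~\eqref{eq:slow} show that $\Omega$ consists of eigenvaluations. By Corollary~\ref{cor:structure}, they all have $e\le1$, and the roots of $\chi(\l X)$ are simple and lie in the closed unit disk.

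For $\beta>1$, call a maximal interval of integers on which $b_n\ge\beta$ a \emph{$\beta$-excursion}.

\smallskip
\noindent\emph{Step 2: for each $P\in R\setminus\{0\}$, the oscillation of $v_n(P)$ on a $\beta$-excursion tends to $0$ as $\beta\to\infty$, uniformly in the excursion.}
The values $v_n(P)$ lie in $[0,\deg P]$. It is therefore enough to prove the following, for each transcendental number $t$ and each small $\eta>0$: if $\beta$ is large, then $v_n(P)$ cannot cross the interval $[t-\eta,t+\eta]$ during a $\beta$-excursion.

Any $v\in\Omega$ with $v(P)=t$ has $e=0$, by Corollary~\ref{cor:structure}. By the last assertion of Proposition~\ref{prop:local} and compactness, for $\eta$ small and $\beta$ large we have
\[
\d_n(\psi_P)=\d_n(\psi_\ell)=0\quad\text{whenever }b_n\ge\beta\text{ and }|v_n(P)-t|\le\eta .
\]
By~\eqref{eq:slow}, for $\beta$ large a crossing contains an interval $[n_0,n_1]$ of such indices with $|v_{n_1}(P)-v_{n_0}(P)|\ge\eta$. Let $u_n$ be either $b_n$ or $\d_n(P)/\l^n=b_nv_n(P)$. By~\eqref{eq:defect},
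\[
u_n=\sum_\zeta c_\zeta\,\zeta^{n-n_0}\quad\text{for }n_0\le n\le n_1+m,
\]
where $\zeta$ runs over the roots of $\chi(\l X)$. The coefficients $c_\zeta$ with $\zeta\ne1$ are fixed linear functions of the differences $u_{n_0+j+1}-u_{n_0+j}$, $0\le j<m$. By Step~1 and~\eqref{eq:slow}, these are $o(b_{n_0})$ as $\beta\to\infty$. Since $|\zeta|\le1$, we get $u_{n_1}-u_{n_0}=o(b_{n_0})$ for both choices of $u$. Hence $v_{n_1}(P)-v_{n_0}(P)=o(1)$, a contradiction.

\smallskip
\noindent\emph{Step 3: conclusion.}
Cover $\Omega$ by finitely many of the open sets given by Proposition~\ref{prop:local} for $\psi=\psi_\ell$. By Step~2 and the Lebesgue number lemma, we can fix $\beta$ so large that on each $\beta$-excursion $I$ the $v_n$ stay in a single one of them. Write $I=I_1\cup I_2$ as in the proposition. All bounds below are independent of $I$.

Since $b_{n+1}\asymp b_n$, the sequence $b_n$ is bounded at any bounded distance from the left end of $I$, and from its right end if $I$ is finite. Apart from a bounded number of indices, $I_1$ is a union of a bounded number of intervals on which $b_n$ satisfies the recurrence with characteristic polynomial $\chi(\l X)$. On each of them $b_n$ is at most a constant times its first value. So $b_n$ is bounded on $I_1$, and near the left end of $I_2$.

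On $I_2$, the sequence $b_n$ satisfies the recurrence with characteristic polynomial $\chi(\l X)(\l^pX^p-q)$. This polynomial belongs to a fixed finite set, and its roots have multiplicity at most two. Thus
\begin{equation}\label{eq:exp}
b_n=\sum_\zeta(c_\zeta+c'_\zeta n)\,\zeta^n\quad\text{on }I_2 .
\end{equation}
Suppose that $I$ is finite. We may assume that $I_2$ is much longer than the order of the recurrence. Each summand in~\eqref{eq:exp} is a fixed linear function of a bounded number of neighboring values of $b_n$, so it is bounded near both ends of $I_2$. It is then bounded on all of $I_2$: use the left end if $|\zeta|<1$, the right end if $|\zeta|>1$, and the convexity of $n\mapsto|c_\zeta+c'_\zeta n|$ if $|\zeta|=1$.

So $b_n$ is bounded on the union of the finite excursions. As it is unbounded, there is an infinite excursion, and its segment $I_2$ is non-empty. This proves that $d_n$ is linear recurrent.

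Because $b_n^{1/n}\to1$, no root with $|\zeta|>1$ occurs in~\eqref{eq:exp} for this excursion. Hence $b_n=n\tau_n+O(1)$, where $\tau_n=\sum_{|\zeta|=1}c'_\zeta\zeta^n$, and the coefficients of $\tau_n$ are not all zero. By the invertibility of the Vandermonde matrix, the maximum of $|\tau_n|$ over any $m+p$ consecutive indices is bounded below by a positive constant. Since $b_{n+1}\asymp b_n$, we get $b_n\asymp n$.\qed

\subsection{Proof of Corollary B}
For an automorphism of $\A^3$ we have $\l_3=1$ and $\deg_2(f^n)=\deg(f^{-n})$, so $\l_2(f)=\l_1(f^{-1})$ and Theorem~A applies. In the non-resonant case, $\deg(f^n)\asymp\l_1^n$ by Theorem~C. If both $f$ and $f^{-1}$ were resonant, we would have $\l_1=\l_1^4$.\qed

%%%%%%%%%%

\section{Proof of Theorem~D}\label{sec:pfD}

Since $\l_1=1$, all dynamical degrees equal $1$, and $f$ is birational. Put $x_n=\log d_n$ and $y_n=\log\deg(f^{-n})=\log\deg_2(f^n)$. Both sequences are $o(n)$ and have bounded increments. Write $\Delta^2x_n=x_{n+1}-2x_n+x_{n-1}$. We claim that
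\begin{equation}\label{eq:toda}
|\Delta^2x_n|\le Ce^{y_n-2x_n},\qquad|\Delta^2y_n|\le Ce^{\kappa(x_n-2y_n)},
\end{equation}
with $\kappa=1$ if $f$ is an automorphism, and $\kappa=1/2$ in general.

The first bound is~\eqref{eq:ratio}. For an automorphism, the second is~\eqref{eq:ratio} for $f^{-1}$. The case $\kappa=1/2$ comes from Hu's use of Ptolemy's inequality~\cite{Hu}, and we give the short argument. For nef classes $A,A',B,B',N$ on a smooth projective threefold,
\begin{equation}\label{eq:ptolemy}
\left|\sqrt{(ABN)(A'B'N)}-\sqrt{(AB'N)(A'BN)}\right|\le\sqrt{(AA'N)(BB'N)} .
\end{equation}
Indeed, by the Hodge index theorem, the Gram matrix of $A,A',B,B'$ on $N$ has at most one positive eigenvalue. This remains true when its non-negative diagonal is replaced by zero, and the determinant is then non-positive. If $r,s,t$ are the three square roots in~\eqref{eq:ptolemy}, this determinant equals $-(r+s+t)(s+t-r)(r+t-s)(r+s-t)$. So $r,s,t$ satisfy the triangle inequalities.

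Let $L_j$ be the pullback of the hyperplane class by $f^{-j}$, on a common smooth model. For some $C$ independent of $j$, the classes $CL_j-L_{j+1}$ and $CL_{j+1}-L_j$ are effective. Apply~\eqref{eq:ptolemy} to $(A,A',B,B')=(L_{n+1},L_n,L_0,L_1)$ and $N\in\{L_0,L_1\}$. This shows that the ratio $(L_{n+1}BN)/(L_nBN)$, which is bounded away from $0$ and $\infty$, changes by $O(e^{x_n/2-y_n})$ when $B=L_0$ is replaced by $L_1$. The ratio is symmetric in $B$ and $N$. It equals $e^{y_{n+1}-y_n}$ for $B=N=L_0$, and $e^{y_n-y_{n-1}}$ for $B=N=L_1$. This proves~\eqref{eq:toda}.

Let $(\alpha,\beta)=(2,2)$ if $\kappa=1$, and $(\alpha,\beta)=(8/3,10/3)$ if $\kappa=1/2$. Then $2\alpha-\beta=2=\kappa(2\beta-\alpha)$. For $\varepsilon>0$, let $\mu\ge0$ be the largest of all the numbers
\[
x_n-\alpha\log(n+1)-\varepsilon n,\qquad y_n-\beta\log(n+1)-\varepsilon n\qquad(n\ge0).
\]
If $\mu>0$, it is attained at some $n\ge1$. Suppose that it is attained by the first sequence. Then $\Delta^2x_n\le-\alpha(n+1)^{-2}$ and $2x_n-y_n\ge\mu+2\log(n+1)$, so~\eqref{eq:toda} gives $\alpha\le Ce^{-\mu}$. If it is attained by the second sequence, we get $\beta\le Ce^{-\kappa\mu}$ in the same way. Hence $\mu$ is bounded independently of $\varepsilon$. Letting $\varepsilon\to0$, we obtain $d_n=O(n^\alpha)$.\qed

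%%%%%%%%%%

\section{An example}\label{sec:ex}

We adapt the argument of Hasselblatt and Propp~\cite{HP} to a polynomial map. Let
\[
\phi(x,y,z)=(x^3y,\,y^3z,\,z^3x),\qquad h(x,y,z)=(x,\,y,\,z+(x+y)^2),\qquad f=h^{-1}\circ\phi\circ h .
\]
The matrix of $\phi$ has eigenvalues $4,\zeta,\bar\zeta$, where $\zeta^2-5\zeta+7=0$. By~\cite{FW,Li}, the dynamical degrees of $f$ are $\l_1=4$, $\l_2=4\sqrt7$ and $\l_3=28$. In particular $f$ is not resonant. The ratio $\zeta/\bar\zeta$ is not a root of unity, since its trace is $11/7$.

Let $\alpha_n,\beta_n,\gamma_n$ be the degrees of the components of $\phi^n\circ h$. Each is the sum of $\frac43\,4^n$ and a linear combination of $\zeta^n$ and $\bar\zeta^n$. Moreover
\[
t_n:=\beta_n-\alpha_n=\frac{\zeta^n-\bar\zeta^n}{\zeta-\bar\zeta}\ne0\quad\text{for }n\ge1 .
\]
Hence, for $n$ large,
\[
\deg(f^n)=2\max\{\alpha_n,\beta_n\}=\alpha_n+\beta_n+|t_n| .
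\]
If this sequence were linear recurrent, so would be $t_n+|t_n|$. The latter vanishes infinitely often, but on no infinite arithmetic progression, which contradicts the Skolem--Mahler--Lech theorem. So Theorem~A fails without the assumption $\l_3<\l_1$.

Finally, by equidistribution of the argument of $\zeta^n$, the sequence $7^{-n/2}\big(\deg(f^n)-\frac83\,4^n\big)$ has positive mean. As $\l_2/\l_1=\sqrt7$, the error term in Theorem~C cannot be improved.

\end{document}
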